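# Sharp decoupling for all translation–dilation invariant systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $l^qL^p$ decoupling exponent, for $2\le q\le p<\infty$, of every translation–dilation invariant system of polynomials, in every dimension and degree, over $\mathbb R$ and over $\mathbb Q_\ell$. This answers a question of Guo and Zorin-Kranich. We deduce the exact exponent in the multidimensional Vinogradov mean value problem for all monomial systems, all systems in two variables, and all systems generated by a nonsingular cubic form. The proof is self-contained and uses no induction on the degree.

## 1. Introduction

### Setting

Let $F$ be $\mathbb R$ or $\mathbb Q_\ell$, with standard additive character $e$. A *translation–dilation invariant (TDI) system* in $d$ variables is a space
$$V=V_1\oplus\dots\oplus V_k,$$
where $V_j$ is a space of forms of degree $j$ on $F^d$, $V_1$ consists of all linear forms, and $\partial_iV_j\subset V_{j-1}$ for $j\ge2$. After redundant variables are discarded, these are the systems of Parsell, Prendiville and Wooley [PPW]. Any finite set of forms generates one by differentiation. Put
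$$n=\dim V,\qquad K=\sum_j j\dim V_j .$$
The *moment manifold* is $\Phi:F^d\to V^*$, $\Phi(\xi)(x)=x(\xi)$. In a basis $P_1,\dots,P_n$ of $V$ it is $\xi\mapsto(P_1(\xi),\dots,P_n(\xi))$.

Let $\mathcal O=\{t\in F:|t|\le1\}$. A *scale* is a number $\delta=|t|$, where $t=2^{-m}$ in the real case and $t=\ell^m$ in the $\ell$-adic case, with $m\ge 0$. Let $\mathcal P_\delta$ be the subdivision of $\mathcal O^d$ into $\delta^{-d}$ closed cubes $\theta=a_\theta+t\mathcal O^d$ of radius $\delta$. In the $\ell$-adic case take $a_\theta\in\{0,\dots,\ell^m-1\}^d$.

For a polynomial $x$, let $\|x\|$ be the sum (real case) or maximum ($\ell$-adic case) of the absolute values of its coefficients. Define automorphisms of $V$ by
$$L_{a,t}x=x(a+t\,\cdot)-x(a),\qquad L_\theta=L_{a_\theta,t}.$$
Fix any $A\ge2$. The usual box around $\Phi(\theta)$ is
$$\mathcal U_\theta=\{\lambda\in V^*:\ |\lambda(x)-x(a_\theta)|\le A\|L_\theta x\|\ \text{ for all }x\in V\}.$$
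A Schwartz function on $V$ is *adapted to* $\theta$ if its Fourier support lies in $\mathcal U_\theta$. Let $D(\delta)$ be the least constant such that
$$\Big\|\sum_{\theta\in\mathcal P_\delta}f_\theta\Big\|_p\le D(\delta)\Big(\sum_{\theta\in\mathcal P_\delta}\|f_\theta\|_p^q\Big)^{1/q}\tag{1}$$
whenever each $f_\theta$ is adapted to $\theta$.

### Results

For a *flag* of subspaces $W\subset H\subset F^d$, define
$$V^{W,H}=\{x\in V:\ (\partial_vx)|_H=0\ \text{ for all }v\in W\},\qquad K(W,H)=\sum_j j\dim\big(V_j/V_j^{W,H}\big).$$

**Theorem 1.** For every TDI system, all $2\le q\le p<\infty$ and all $\varepsilon>0$,
$$\delta^{-\Gamma}\lesssim D(\delta)\lesssim_\varepsilon\delta^{-\Gamma-\varepsilon},$$
where
$$\Gamma=\Gamma(V)=\max_{W\subset H\subset F^d}\Big[\Big(\frac12-\frac1q\Big)\dim H+\frac{\dim W}{2}-\frac{K(W,H)}p\Big].$$

Now suppose that $V$ is spanned by integral forms. Let $J_s(N)$ count the solutions $\xi_1,\dots,\xi_{2s}\in\{1,\dots,N\}^d$ of
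$$x(\xi_1)+\dots+x(\xi_s)=x(\xi_{s+1})+\dots+x(\xi_{2s})\qquad\text{for all }x\in V.$$
Put
$$E(W,H)=d+(s-1)\dim H+s\dim W-K(W,H),$$
and let $E_{\mathbb Q}$ and $E_F$ be its maxima over flags in $\mathbb Q^d$ and $F^d$.

**Theorem 2.** For every integer $s\ge1$ and every completion $F$ of $\mathbb Q$,
$$N^{E_{\mathbb Q}}\lesssim J_s(N)\lesssim_\varepsilon N^{E_F+\varepsilon}.$$

**Corollary 3.** We have $J_s(N)=N^{E_{\mathbb Q}+o(1)}$ in each of the following cases.

1. $V$ is spanned by monomials. Then $E_{\mathbb Q}$ is attained on a flag of coordinate subspaces.
2. $d=2$. If $m$ is the largest integer such that $V$ contains the $m$-th power of a nonzero rational linear form, then
$$E_{\mathbb Q}=\max\big(2s,\ 3s-K+\tfrac12m(m+1),\ 4s-K\big).$$
The middle term can be omitted if $V$ is generated by one binary form that is not a multiple of a power of a linear form.
3. $V$ is generated by a nonsingular cubic form. Then $E_{\mathbb Q}=\max(sd,\ 2sd-3d-3)$.
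4. $V$ is arbitrary and $2s\ge\max(K+1,\,k(k+1))$. Then $E_{\mathbb Q}=2sd-K$.

In general, the flags with $E(W,H)>E_{\mathbb Q}$ form a projective algebraic set over $\mathbb Q$ with no rational point. Theorem 2 determines the exponent of $J_s(N)$ unless this set violates the Hasse principle. We do not settle the counting problem in that remaining case. Theorem 1 has no such exception.

Theorem 1 also applies to manifolds without symmetry. Let $\Psi$ be a smooth immersion of a neighbourhood of $[-1,1]^d$ into $\mathbb R^n$. Let $T^r_\xi$ be the span of its derivatives of orders $1,\dots,r$ at $\xi$. Let $V^\xi_j$ consist of the degree $j$ Taylor terms at $\xi$ of the functions $z\cdot\Psi$ with $z\perp T_\xi^{j-1}$.

**Theorem 4.** Suppose that each $\dim T^r_\xi$ is independent of $\xi$ and that $T_\xi^k=\mathbb R^n$. Then each $V^\xi=\bigoplus_jV_j^\xi$ is a TDI system. If each $f_\theta$ has Fourier support in the convex hull of $\Psi(\theta)$, dilated by a fixed factor about $\Psi(a_\theta)$, then (1) holds with constant $C_\gamma\delta^{-\gamma}$ for every $\gamma>\max_\xi\Gamma(V^\xi)$.

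For a connected real-analytic manifold not contained in a hyperplane, the hypotheses hold off a proper analytic subset. We do not claim that Theorem 4 is always sharp.

### Previous results

For $d=1$, sharp real decoupling is due to Bourgain and Demeter [BD] in degree two and to Bourgain, Demeter and Guth [BDG] in general. Wooley [W1, W2] obtained the corresponding mean value estimates by efficient congruencing.

For $k=2$, Oh [O] treated nondegenerate three-dimensional surfaces in $\mathbb R^6$. Guo, Oh, Zhang and Zorin-Kranich [GOZZ] later treated all real quadratic systems. Their formula is the case $k=2$ of Theorem 1.

For $d\ge2$ and $k\ge3$, sharp results were, to my knowledge, confined to special families:

- all monomials of degree at most $k$, by Bourgain, Demeter and Guo [BDGuo] for $(d,k)=(2,3)$ and by Guo and Zhang [GZ] in general;
- the monomials $\xi^\alpha$ with $\alpha_i\le k_i$ and $|\alpha|\le k$, by Guo and Zorin-Kranich [GZK] (see [W3] for a recent arithmetic treatment of one such family and its relatives);
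- systems generated by a binary cubic form, by Guo [G].

For arbitrary systems, [PPW] proved $J_s(N)\lesssim N^{2sd-K+\varepsilon}$ for $s\ge n(k+1)$. Corollary 3(4) at least halves this threshold.

Guo and Zorin-Kranich [GZK, §1.5] posed the problem for all monomial systems and for general TDI systems. They observed that the existing method fails already for $(\xi_1,\xi_2,\xi_1^2,\xi_1\xi_2,\xi_1^3)$. For this system Corollary 3 gives the exponent $\max(2s,3s-3,4s-9)$.

### Method

The method of [BDG] applies a separate Brascamp–Lieb inequality to the osculating spaces of each order ("ball inflation") and links these by induction on the degree. For a general system these inequalities have losses, which may be attained on different subspaces.

We instead fix one probability measure on physical space and record the cost of each inflation as an entropy. We average these costs logarithmically over the frequency scale. Only then do we apply a *single* Brascamp–Lieb inequality, involving all orders at once. By symmetry, its extremal subspace is translation and dilation invariant, and its loss is exactly the one in Theorem 1.

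Several ingredients are borrowed. The broad–narrow decomposition is from [BG], with the variable degree of multilinearity of [BDGuo, GZ]. Varieties are handled by Oh's tangent plane argument [O], which builds on [PS]. Scale-dependent Brascamp–Lieb inequalities [M] entered decoupling in [GOZZ]. Freezing directions over a large constant ratio of scales is as in [Gu].

## 2. Preliminaries

Constants may depend on $F,V,p,q,A$. For $\theta\in\mathcal P_\delta$,
$$\delta^k\|x\|\lesssim\|L_\theta x\|\lesssim\delta\|x\|,\qquad|\det L_\theta|=\delta^K.\tag{2}$$
Since $A\ge2$, for every $\xi\in\theta$ we have
$$\Phi(\xi)+\{\lambda:\ |\lambda(x)|\le\|L_\theta x\|\text{ for all }x\}\subset\mathcal U_\theta.\tag{3}$$

The substitution $f(x)=e(x(a_\tau))g(L_\tau x)$ identifies functions adapted to subcubes of $\tau$ with functions adapted to the corresponding subcubes of $\mathcal O^d$. We call this *rescaling*.

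The map $x\mapsto x(a_\theta+t\,\cdot)$ does not increase the coefficient norm, constant term included. Hence $\mathcal U_\theta\subset\mathcal U_{\mathcal O^d}$, and by rescaling $\mathcal U_\theta\subset\mathcal U_\tau$ for $\theta\subset\tau$. Given $f=\sum_{\theta\in\mathcal P_\delta}f_\theta$, the function $f_\tau=\sum_{\theta\subset\tau}f_\theta$ is therefore adapted to $\tau$.

We use the following iteration principle. Suppose a finite function $D'$ on scales satisfies
$$D'(\delta)\le\max_{\delta\le\sigma<1}\sigma^{-\gamma}D'(\delta/\sigma)\quad\text{for all small }\delta.\tag{4}$$
Then $D'(\delta)\lesssim\delta^{-\gamma}$, by induction on the scale.

### Envelopes

Put $\omega(x)=(1+\|x\|)^{-K-1}$, which is integrable because $K\ge n$. Define
$$\omega_\tau(x)=|\det L_\tau|\,\omega(L_\tau x),\qquad\omega_\rho(x)=\rho^{-n}(1+\|x\|/\rho)^{-K-1},$$
where $\tau$ is a cube and $\rho$ is the reciprocal of a scale. Then
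$$\omega_\tau*\omega_\theta\lesssim\omega_\theta\quad(\theta\subset\tau),\qquad\omega_\rho*\omega_{\rho'}\lesssim\omega_{\rho'}\quad(\rho\le\rho').\tag{5}$$

To see this, suppose $v\ge0$, $\int v\lesssim1$ and $v(y)\lesssim\|y\|^{-K-1}$. Then $v*\omega(x)\lesssim\omega(x)$: this is trivial for $\|x\|\le1$, and otherwise follows by splitting the integral at $\|y\|=\|x\|/2$. Let $R\ge1$ be the ratio of the two radii in (5). After a change of variables, the two claims are the cases $v(y)=R^K\omega(L_\tau L_\theta^{-1}y)$ and $v(y)=R^n(1+R\|y\|)^{-K-1}$. The first is admissible because $\|L_\tau L_\theta^{-1}y\|\gtrsim R\|y\|$.

Define $G_\tau=|f_\tau|^2*\omega_\tau$.

**Lemma 5.** We have
$$|f_\tau|^2\lesssim G_\tau,\qquad\|G_\tau\|_{p/2}\lesssim\|f_\tau\|_p^2,\qquad G_\tau(x+y)\le(1+\|L_\tau y\|)^{K+1}G_\tau(x).\tag{6}$$
If $\tau'$ runs over the subcubes of $\tau$ of a radius $\sigma\ge\delta$, then for each fixed $C\ge1$,
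$$\operatorname*{avg}_{B(x,C/\sigma)}G_\tau\lesssim_C\sum_{\tau'}G_{\tau'}(x),\qquad G_\tau\lesssim\sigma^{-d}\sum_{\tau'}G_{\tau'}.\tag{7}$$

*Proof.* We can write $f_\tau=f_\tau*\phi$ with $|\phi|\lesssim\omega_\tau$. So (6) follows from Cauchy–Schwarz, Young's inequality and the form of $\omega$.

Choose a Schwartz function $\psi$ with compact Fourier support and $|\psi|\ge1$ on $B(0,C)$, and let $|t|=\sigma$. The functions $y\mapsto f_{\tau'}(x+y)\psi(ty)$ have boundedly overlapping Fourier supports, as one sees by projecting to $V_1^*$. Plancherel, (6) and (2) give
$$\operatorname*{avg}_{B(x,C/\sigma)}|f_\tau|^2\lesssim\sum_{\tau'}\sigma^n\int G_{\tau'}(x+y)|\psi(ty)|^2\,dy\lesssim\sum_{\tau'}G_{\tau'}(x).$$
Also $|f_\tau|^2\lesssim\sigma^{-d}\sum G_{\tau'}$ by Cauchy–Schwarz. Convolve both inequalities with $\omega_\tau$ and use (5). ∎

### Entropy

Fix a basis in each vector space that occurs, and give the unit grid cells measure one. For a bounded random vector $X$, let $[X]_\rho$ be the grid cell of side $\rho$ that contains it, and put $[X]=[X]_1$. We write $\mathbf H$ for Shannon entropy.

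If one discrete random variable determines another up to $O(1)$ possibilities, then the conditional entropy of the second given the first is $O(1)$. In particular, translations, bounded perturbations and fixed changes of basis alter $\mathbf H[X]$ by $O(1)$.

We also use Jensen's inequality in the following form, for a probability vector $(p_z)$ and positive numbers $g_z$:
$$\sum_zp_z\log g_z+\mathbf H(p_z)\le\log\sum_zg_z.\tag{8}$$

## 3. One Brascamp–Lieb inequality for all orders

The next lemma is an entropy form, in the spirit of [CC], of Maldague's inequality [M]. We include a proof, following the induction of [BCCT], that works over both kinds of field.

**Lemma 6.** Let $\pi_i:\mathcal E\to\mathcal E_i$, $1\le i\le J$, be linear maps of finite-dimensional spaces. Suppose that $b,c_1,\dots,c_J\ge0$ satisfy
$$\dim U\le b+\sum_ic_i\dim\pi_iU\quad\text{for all subspaces }U\subset\mathcal E.\tag{9}$$
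Then every random vector $X$ with values in a ball of radius $R\ge1$ satisfies
$$\mathbf H[X]\le b\log R+\sum_ic_i\mathbf H[\pi_iX]+O(1),$$
with a constant independent of $X$ and $R$.

*Proof.* We induct on $\dim\mathcal E$, the case of dimension zero being trivial. Condition (9) consists of finitely many distinct inequalities, so it defines a polyhedron of points $(b,c)\in[0,\infty)^{J+1}$. Each of its points dominates, coordinate by coordinate, a convex combination of vertices. Entropies are nonnegative, so we may assume that $(b,c)$ is a vertex.

Suppose equality holds in (9) for some $U\ne0,\mathcal E$. Then (9) holds on $U$ with $(b,c)$. By subtraction, it holds for the induced maps $\mathcal E/U\to\mathcal E_i/\pi_iU$ with $(0,c)$.

Put $Y=[X\bmod U]$ and $Y_i=[\pi_iX\bmod\pi_iU]$. Given $Y$, the vector $X$ lies within $O(1)$ of a translate of $U$. The induction hypothesis therefore gives
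$$\mathbf H(Y)\le\sum c_i\mathbf H(Y_i)+O(1),$$
$$\mathbf H([X]\mid Y)\le b\log R+\sum c_i\mathbf H([\pi_iX]\mid Y)+O(1).$$
Each of $Y$ and $[\pi_iX]$ determines $Y_i$ up to $O(1)$ possibilities. Hence
$$\mathbf H(Y_i)+\mathbf H([\pi_iX]\mid Y)\le\mathbf H[\pi_iX]+O(1).$$
Adding the two earlier inequalities now proves the claim.

If there is no such $U$, then at least $J$ coordinates of the vertex vanish. If $c=0$, then $b\ge\dim\mathcal E$. Otherwise $b=0$ and just one $c_i$ is nonzero, and (9) forces $\pi_i$ to be injective and $c_i\ge1$. The conclusion is trivial in both cases. ∎

Let $\pi_{r,\xi}:V\to V_1\oplus\dots\oplus V_r$ send $x$ to the part of $L_{\xi,1}x$ of degree at most $r$. This is the Taylor jet of $x$ at $\xi$ without its constant term, and the map is surjective. For a subspace $U\subset V$, put
$$\kappa_r(U)=\min_{\xi\in F^d}\operatorname{codim}\pi_{r,\xi}U.$$
The minimum is attained at every $\xi$ outside the zero set of a suitable minor, which is a nonzero polynomial of degree at most $nk$.

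**Lemma 7.** For every subspace $U\subset V$,
$$\frac p2\kappa_1(U)+\sum_{r=1}^{k-1}\kappa_r(U)-k\operatorname{codim}U\ \le\ \beta:=\max_{W\subset F^d}\Big(\frac p2\dim W-K(W,F^d)\Big).$$

*Proof.* We combine submodularity with symmetry, as in [ABRS, §6]. Call the left side $\beta(U)$. For any linear map $\pi$,
$$\dim\pi(U+U')+\dim\pi(U\cap U')\le\dim\pi U+\dim\pi U'.$$
Applying this at a point $\xi$ that is generic for all four subspaces gives
$$\beta(U+U')+\beta(U\cap U')\ge\beta(U)+\beta(U').$$
So a sum of maximizers is a maximizer, and there is a unique largest maximizer $U$.

Since $\pi_{r,\xi}L_{a,t}=L_{0,t}\pi_{r,a+t\xi}$, the function $\beta(\cdot)$ is invariant under all $L_{a,t}$ with $t\neq0$. Hence so is $U$. It follows that $U=\bigoplus U_j$ is graded and that $\pi_{r,\xi}U=U_1\oplus\dots\oplus U_r$ for all $\xi$. With $m_j=\dim V_j/U_j$,
$$\beta(U)=\frac p2m_1+\sum_j(k-j)m_j-k\sum_jm_j=\frac p2m_1-\sum_jjm_j.$$

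Let $W\subset F^d$ be the annihilator of $U_1$, so that $\dim W=m_1$. The differential of any $x\in U$ at any point lies in $U_1$. Thus $U\subset V^{W,F^d}$, and $\sum jm_j\ge K(W,F^d)$. ∎

## 4. The transverse estimate

Fix $\gamma>\Gamma$. For $f=\sum_{\theta\in\mathcal P_\delta}f_\theta$, put
$$\|f\|_*=\max_{\delta\le\sigma<1}\sigma^{-\gamma}\Big(\sum_{\tau\in\mathcal P_\sigma}\|f_\tau\|_p^q\Big)^{1/q}.$$
Let $\gamma'=\gamma-d(\frac12-\frac1q)$. Taking $H=F^d$ in the definition of $\Gamma$ shows that $\beta<p\gamma'$. Fix $\epsilon\in(0,1)$ such that
$$\beta':=\beta+(p/2+k)n\epsilon<p\gamma'.$$

From now on a *variety* is the zero set of a nonzero polynomial of degree at most $nk$. A tuple $\xi_1,\dots,\xi_M\in\mathcal O^d$ is *transverse* if each variety contains at most $\epsilon M$ of its terms. For such a tuple, Lemma 7 gives, for every $U\subset V$,
$$\frac1M\sum_{i=1}^M\Big(\frac p2\operatorname{codim}\pi_{1,\xi_i}U+\sum_{r=1}^{k-1}\operatorname{codim}\pi_{r,\xi_i}U\Big)-k\operatorname{codim}U\le\beta'.\tag{10}$$

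**Proposition 8.** For each transverse tuple there is $R>1$ with the following property. Given cubes $\alpha_i\subset B(\xi_i,1/R)$ and $\eta>0$, for all sufficiently small $\delta$ and all $f$,
$$\int_V\prod_{i=1}^MG_{\alpha_i}^{p/(2M)}\le\eta\|f\|_*^p.$$

*Proof.* We will choose $R$ to be the reciprocal of a small scale. Fix $m_0\ge1$ such that $R^{-m_0}$ is at most the radius of each $\alpha_i$. Let $m_1>m_0$ be large, and assume $\delta\le R^{-m_1}$.

In this proof, implicit constants may depend on the tuple, but not on $R$, $m_0$, $m_1$ or the cubes. Constants $C'$ may also depend on $R$ and $m_0$, but not on $m_1$. No constant depends on $f$ or $\delta$.

Normalize $\|f\|_*=1$. We may assume that all $f_{\alpha_i}\ne0$.

**Step 1: one random point.** Let $I$ be the integral in the statement, restricted to an arbitrary ball. We bound $I$ independently of the ball. Let $X$ be a random point of the ball with density $I^{-1}\prod G_{\alpha_i}^{p/(2M)}$, and put
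$$h_j=\mathbf H[X]_{R^j}+nj\log R.$$
The differential entropy of $X$ is at most $h_0$, so
$$\log I\le\frac p{2M}\sum_i\mathbb E\log G_{\alpha_i}(X)+h_0.\tag{11}$$

For $\pi$ equal to the identity or to some $\pi_{r,\xi_i}$, define
$$\Delta_j(\pi)=\operatorname{rank}(\pi)\log R-\mathbf H\big([\pi X]_{R^j}\mid[X]_{R^{j+1}}\big).$$
Then $-O(1)\le\Delta_j(\pi)\le n\log R$. Put
$$a_r(j)=\frac1M\sum_i\Delta_j(\pi_{r,\xi_i}),\qquad a(j)=\Delta_j(\mathrm{id})=h_{j+1}-h_j.$$

List the maps occurring in (10) as $\pi_\nu$, and let $c_\nu$ be their coefficients divided by $k$. Then (10) is exactly (9) with
$$b=\beta'/k+n-\sum_\nu c_\nu\operatorname{rank}\pi_\nu,$$
and the case $U=0$ shows $b\ge0$. Condition on $[X]_{R^{j+1}}$, dilate cells of side $R^j$ to unit size, and apply Lemma 6. This gives, for all $j\ge0$,
$$\frac p2a_1(j)+\sum_{r=1}^{k-1}a_r(j)-k\,a(j)\le\beta'\log R+O(1).\tag{12}$$

**Step 2: the cost of one inflation.** Suppose that $g>0$ is continuous and satisfies
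$$g(x+y)\lesssim g(x)\quad\text{whenever }\|y\|\lesssim R^{j+1}\text{ and }\|\pi y\|\lesssim R^j.\tag{13}$$
Here the constant on the left may depend on the two constants on the right. We claim that, for a suitable $C=O(1)$,
$$\mathbb E\log g(X)\le\mathbb E\log\operatorname*{avg}_{B(X,CR^{j+1})}g+\Delta_j(\pi)+O(1).\tag{14}$$

Condition on $[X]_{R^{j+1}}=Q$. Let $Q'$ be a ball about a point of $Q$ whose radius is a large constant times $R^{j+1}$. For each cell $z$ of side $R^j$ that meets $\pi Q$, the slab $Q'\cap\pi^{-1}z$ has measure $\gtrsim R^{-\operatorname{rank}\pi}|Q'|$. By (13), $g$ is comparable on this slab to a constant $g_z$. The slabs are disjoint, so
$$\sum_zg_z\lesssim R^{\operatorname{rank}\pi}\operatorname*{avg}_{Q'}g.$$
Apply (8) to the conditional law of $[\pi X]_{R^j}$ and average over $Q$. This proves (14).

**Step 3: from radius $1$ to radius $R^m$.** Fix $i$ and $m$ with $m_0\le m\le m_1$. For $m_0\le j\le m$, put
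$$S_j=\sum_{\tau\in\mathcal P_{R^{-j}},\ \tau\subset\alpha_i}G_\tau.$$
If $\tau\subset\alpha_i$, then $|a_\tau-\xi_i|\le1/R$, and hence
$$\|\pi_{r,a_\tau}y\|\lesssim\|\pi_{r,\xi_i}y\|+\|y\|/R.\tag{15}$$
For $\tau$ of radius $R^{-j}$ we also have
$$\|L_\tau y\|\lesssim R^{-j}\|\pi_{1,a_\tau}y\|+R^{-2j}\|y\|.$$
Since $j\ge1$, these bounds and (6) show that $S_j$ satisfies (13) with $\pi=\pi_{1,\xi_i}$.

By (7), the average of $S_j$ over $B(x,CR^{j+1})$ is $\lesssim S_{j+1}(x)$ for $j<m$, and $G_{\alpha_i}\le C'S_{m_0}$. Iterating (14) gives
$$\mathbb E\log G_{\alpha_i}(X)\le\mathbb E\log S_m(X)+\sum_{0\le j<m}\Delta_j(\pi_{1,\xi_i})+O(m)+C'.\tag{16}$$

**Step 4: from radius $R^m$ to radius $R^{km}$.** Now keep the frequency scale fixed, with $\tau\in\mathcal P_{R^{-m}}$. Omitting the cubes with $f_\tau=0$, put
$$\Sigma=\Big(\sum_\tau\|f_\tau\|_p^2\Big)^{1/2},\qquad T=\Sigma^{p-2}\sum_{\tau\subset\alpha_i}\|f_\tau\|_p^{2-p}G_\tau^{p/2}.$$
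Hölder's inequality, (6), (2) and $\|f\|_*=1$ give
$$S_m^{p/2}\le T\lesssim T*\omega_{R^m},\qquad\int T\lesssim\Sigma^p\le R^{-p\gamma'm}.\tag{17}$$

Let $1\le r<k$ and $rm\le j<(r+1)m$. We check that $T*\omega_{R^j}$ satisfies (13) with $\pi=\pi_{r,\xi_i}$. Take $y$ as in (13) and a cube $\tau\subset\alpha_i$. Write
$$y=y'+y'',\qquad y''=L_{-a_\tau,1}\pi_{r,a_\tau}y.$$
By (15), $\|y''\|\lesssim R^j$, so translation by $y''$ changes $\omega_{R^j}$ by a bounded factor. Also $\pi_{r,a_\tau}y'=0$, so
$$\|L_\tau y'\|\lesssim R^{-(r+1)m}R^{j+1}\le1.$$
Thus translation by $y'$ changes $G_\tau^{p/2}$ by a bounded factor. Summing over $\tau$ proves (13).

By (5), the average of $T*\omega_{R^j}$ over $B(x,CR^{j+1})$ is $\lesssim T*\omega_{R^{j+1}}(x)$. So we may iterate (14) for $m\le j<km$.

At the end, $T*\omega_{R^{km}}$ is comparable to a constant on each cell of side $R^{km}$. Hence (8) gives
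$$\mathbb E\log(T*\omega_{R^{km}})(X)+h_{km}\le\log\int T+O(1).$$
Together with (17), this yields
$$\frac p2\mathbb E\log S_m(X)\le-p\gamma'm\log R-h_{km}+\sum_{r=1}^{k-1}\ \sum_{rm\le j<(r+1)m}\Delta_j(\pi_{r,\xi_i})+O(m).\tag{18}$$

**Step 5: logarithmic averaging.** Combine (11), (16) and (18). For every $m_0\le m\le m_1$,
$$\begin{aligned}\log I\le{}&\frac p2\sum_{j<m}a_1(j)+\sum_{r=1}^{k-1}\ \sum_{rm\le j<(r+1)m}a_r(j)-\sum_{j<km}a(j)\\&-p\gamma'm\log R+O(m)+C'.\end{aligned}\tag{19}$$
The sequences $a_r$ and $a$ do not depend on $m$.

For a bounded sequence $u$ and a fixed integer $t\ge1$,
$$\sum_{m=m_0}^{m_1}\frac1{m^2}\sum_{0\le j<tm}u(j)=t\sum_{j=1}^{m_1}\frac{u(j)}j+O_{t,m_0}(\sup|u|).$$
Indeed, for $tm_0\le j<tm_1$ the coefficient of $u(j)$ on the left is $t/j+O_t(j^{-2}+m_1^{-1})$, and $\sum_{m_1<j<tm_1}1/j=O_t(1)$.

Multiply (19) by $m^{-2}$ and sum over $m$. The range $j<m$ receives weight $1/j$. Each range $rm\le j<(r+1)m$ receives weight $(r+1)/j-r/j=1/j$. The range $j<km$ receives weight $k/j$. The resulting combination is exactly the left side of (12), so
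$$\Big(\sum_{m=m_0}^{m_1}m^{-2}\Big)\log I\le\big((\beta'-p\gamma')\log R+O(1)\big)\log m_1+C'.$$

Since $\beta'<p\gamma'$, we can choose $R$, depending only on the tuple, so that the coefficient of $\log m_1$ is at most $-1$. The sum on the left lies in $(0,2)$. Taking $m_1$ large gives $I\le\eta$. ∎

## 5. Decoupling near a variety

We prove the upper bound in Theorem 1 by induction on $d$, for all systems and all $A$ at once. The case $d=0$ is trivial. From now on, assume the bound in dimension $d-1$.

For $Y\subset F^d$, let $D(Y,\delta)$ be the best constant in (1) when only cubes meeting $Y$ are used. It is monotone and subadditive in $Y$, and it is at most $\delta^{-d}$. Let $Y^\tau\subset\mathcal O^d$ be the rescaled copy of $Y\cap\tau$. Rescaling gives
$$D(Y,\delta)\le D(Y,\sigma)\max_{\tau\in\mathcal P_\sigma}D(Y^\tau,\delta/\sigma)\qquad(\delta\le\sigma).\tag{20}$$

**Proposition 9.** For every $\gamma_1>\Gamma$ and every $A$, we have $D(Y,\delta)\lesssim_{\gamma_1}\delta^{-\gamma_1}$, uniformly over all varieties $Y$.

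*Proof.* Fix $\gamma_0\in(\Gamma,\gamma_1)$.

**Hyperplanes.** Let $Z$ be an affine hyperplane meeting $\mathcal O^d$. Choose an affine bijection $\iota:F^{d-1}\to Z$ such that $\iota(\mathcal O^{d-1})$ contains all points of $Z$ within distance one of $\mathcal O^d$.

The map $x\mapsto x\circ\iota-x(\iota(0))$ sends $V$ onto a TDI system $V'$. Up to a linear change of variables, $V'$ is the restriction of $V$ to the subspace parallel to $Z$. Hence $\Gamma(V')\le\Gamma$. Choose a linear right inverse $\Lambda:V'\to V$.

Suppose that $Y\subset\mathcal O^d$ lies within $\sigma^k$ of $Z$, that $\delta\le\sigma^k$, and that $f$ involves only cubes $\theta\in\mathcal P_\delta$ meeting $Y$. Each corresponding $\mathcal U_\theta$ lies within $O(\sigma^k)$ of $\Phi(\zeta)$, for some $\zeta\in Z$ within $\sigma^k$ of $\theta$. For $\tau\in\mathcal P_\sigma$ and fixed $x\in V$, consider the function
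$$y\mapsto e\big(-(\Lambda y)(\iota(0))\big)\,f_\tau(x+\Lambda y)\qquad(y\in V').$$
Its frequencies have the form $y\mapsto y(\iota^{-1}\zeta)+O_Z(\sigma^k\|y\|)$, with $\zeta\in Z$ within $O(\sigma)$ of $\tau$. By (2), it is adapted to a cube $\tau'\subset\mathcal O^{d-1}$ of radius $\sigma$, with a constant $A'$ independent of $\sigma$. The map $\tau\mapsto\tau'$ has bounded multiplicity.

Apply the induction hypothesis to these functions. Then integrate over $x$ in a complement of $\Lambda V'$, using Minkowski's inequality and $q\le p$. For a sufficiently small scale $\sigma=\sigma_Z$ the constants are absorbed, and
$$\|f\|_p\le\sigma^{-\gamma_0}\Big(\sum_{\tau\in\mathcal P_\sigma}\|f_\tau\|_p^q\Big)^{1/q}.$$

The hyperplanes meeting $\mathcal O^d$ form a compact set. So there is $\kappa>0$ such that every $Y\subset\mathcal O^d$ within $\kappa$ of one of them satisfies
$$D(Y,\delta)\le\max_{\delta\le\sigma<1}\sigma^{-\gamma_0}\max_{\tau\in\mathcal P_\sigma}D(Y^\tau,\delta/\sigma)\qquad(\delta\le\kappa).\tag{21}$$

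**Nonsingular pieces.** Let
$$Y=\{\xi\in\mathcal O^d:\ Q(\xi)=0,\ |\nabla Q(\xi)|\ge c\},$$
where $Q$ is a polynomial and $c>0$. By Taylor's formula, for all sufficiently small cubes $\tau$ the set $Y^\tau$ is empty or lies within $\kappa$ of a hyperplane through one of its points. By (21), the supremum of $D(Y^\tau,\cdot)$ over these cubes satisfies (4) with exponent $\gamma_0$. Hence $D(Y,\delta)\lesssim_Y\delta^{-\gamma_0}$.

**All varieties.** Let $D'(\delta)$ be the supremum of $D(Y,\delta)$ over all varieties. Fix a polynomial $Q$ of norm one and degree at most $nk$. Each zero of $Q$ is a nonsingular zero of some derivative $\partial^\alpha Q$. So its zeros in $\mathcal O^d$ are covered by countably many nonsingular pieces $Y_1,Y_2,\dots$.

Since $\gamma_0<\gamma_1$, there are scales $\sigma_i<1$ with
$$D(Y_i,\sigma_i)\le2^{-i}\sigma_i^{-\gamma_1}.$$
Choose an open set $O_i\supset Y_i$ that meets the same cubes of $\mathcal P_{\sigma_i}$ as $Y_i$ does. Finitely many $O_i$ cover the zeros of $Q$ in $\mathcal O^d$. They also cover those of every $Q'$ near $Q$.

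Rescalings of varieties are varieties. For these $Q'$ and small $\delta$, subadditivity and (20) therefore give
$$D(\{Q'=0\},\delta)\le\sum_i2^{-i}\sigma_i^{-\gamma_1}D'(\delta/\sigma_i),$$
where the sum is finite. By compactness of the set of polynomials of norm one, $D'$ satisfies (4) with exponent $\gamma_1$. ∎

## 6. Proof of Theorem 1

### The upper bound

Keep $\gamma$ and $\epsilon$ from Section 4, and fix $\gamma_1\in(\Gamma,\gamma)$. We show that
$$\|f\|_p\le\|f\|_*\quad\text{for all sufficiently small }\delta.\tag{22}$$
By rescaling, this gives (4) for $D$, and so $D(\delta)\lesssim\delta^{-\gamma}$.

Let $\sigma$ be a small scale, and tile $V$ by cells $B$ of side $\sigma^{-k}$. For each $B$, start with the family of cubes $\alpha\in\mathcal P_\sigma$ such that
$$\|f_\alpha\|_{L^p(B)}\ge\sigma^d\max_{\alpha'}\|f_{\alpha'}\|_{L^p(B)}.$$
Whenever a variety meets more than an $\epsilon$-fraction of the remaining cubes, remove the cubes that it meets. This process stops after $O_\epsilon(\log(1/\sigma))$ steps. Call $B$ *narrow* if no cubes remain, and *broad* otherwise.

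**Narrow cells.** Choose translates $\psi_B$ of a Schwartz function such that $|\psi_B|\ge1$ on $B$, $\sum_B|\psi_B|^p\lesssim1$, and the Fourier supports lie in a ball of radius $O(\sigma^k)$ about the origin. By (2), $\psi_Bf_\alpha$ is adapted to $\alpha$ with a constant $A'$ independent of $\sigma$.

Apply Proposition 9 to each removed family. The cubes excluded at the start contribute at most $\max_\alpha\|f_\alpha\|_{L^p(B)}$. Thus, for narrow $B$,
$$\|f\|_{L^p(B)}\lesssim\log(1/\sigma)\,\sigma^{-\gamma_1}\Big(\sum_\alpha\|\psi_Bf_\alpha\|_p^q\Big)^{1/q}.$$
By Minkowski's inequality, the $L^p$ norm of $f$ on the union of the narrow cells is $\lesssim\log(1/\sigma)\sigma^{\gamma-\gamma_1}\|f\|_*$. Fix $\sigma$ so that this is at most $\frac12\|f\|_*$.

**Broad cells.** Let $\alpha_1,\dots,\alpha_M$ be the cubes remaining for a broad cell $B$. Every tuple in $\alpha_1\times\dots\times\alpha_M$ is transverse. We have
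$$\|f\|_{L^p(B)}\le\sigma^{-2d}\min_i\|f_{\alpha_i}\|_{L^p(B)},$$
and $\sup_B|f_\alpha|^2\lesssim_\sigma\inf_BG_\alpha$ by (6). Hence
$$\int_B|f|^p\lesssim_\sigma\int_B\prod_iG_{\alpha_i}^{p/(2M)}.$$

There are only finitely many possible families $(\alpha_i)$. For each one, cover the compact set $\prod\alpha_i$ by finitely many of the neighbourhoods supplied by Proposition 8. Subdivide the $\alpha_i$ so finely that every product of subcubes lies in one of these neighbourhoods.

By the second inequality in (7), the integral of $|f|^p$ over all broad cells is bounded by a constant times a finite sum of integrals to which Proposition 8 applies. The constant and the tuples of cubes in this sum do not depend on $f$ or $\delta$. Choosing $\eta$ small bounds the total by $2^{-p}\|f\|_*^p$ for small $\delta$. This proves (22).

### The lower bound

Fix a flag $W\subset H$. Put $w=\dim W$, $h=\dim H$ and $U=V^{W,H}$, and write $H=W\oplus W'$. Choose suitably separated sets $\Xi\subset W$ and $\Xi'\subset W'$ near the origin, with
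$$|\Xi|\asymp\delta^{-w},\qquad|\Xi'|\asymp\delta^{-(h-w)},$$
so that the sums $\xi=u+v$, for $u\in\Xi'$ and $v\in\Xi$, lie in distinct cubes of $\mathcal P_\delta$.

Let $|t|=\delta$. For $\xi\in H$, the map $L_{\xi,t}$ preserves $U$. Its determinant on $V/U$ has absolute value $\delta^{K(W,H)}$. Identify $V$ with $(V/U)\times U$ by $x=(\bar x,x_U)$, and define
$$f_\xi(x)=\varsigma_u\,e(x(\xi))\,\phi(L_{\xi,t}\bar x)\,\psi(x_U).$$
Here the $\varsigma_u$ are independent random signs. The Schwartz function $\phi$ is fixed, has $\phi(0)=1$, and has Fourier support in a small ball about the origin. The function $\psi$ has $\|\psi\|_p=1$ and Fourier support sufficiently close to the origin, depending on $\delta$.

By (3), each $f_\xi$ is adapted to its cube. Also $\|f_\xi\|_p\asymp\delta^{-K(W,H)/p}$.

The difference $x(u+v)-x(u)$ depends only on $\bar x$ and is $O(\|\bar x\|)$. So for $\bar x$ in a small fixed ball,
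$$\Big|\sum_vf_{u+v}(x)\Big|\gtrsim\delta^{-w}|\psi(x_U)|\quad\text{for every }u.$$
Averaging over the signs and using $p\ge2$, we find a choice with $\|\sum f_\xi\|_p\gtrsim\delta^{-w-(h-w)/2}$. Therefore
$$D(\delta)\gtrsim\delta^{-(h+w)/2+h/q+K(W,H)/p}.$$
Maximizing over flags completes the proof. ∎

## 7. Counting solutions

Throughout this section, $w=\dim W$ and $h=\dim H$.

*Proof of Theorem 2.* Map $\{1,\dots,N\}^d$ into $\mathcal O^d$, by division by $N$ in the real case and by inclusion in the $\ell$-adic case. This preserves the equations. For some $\delta\asymp1/N$, the image points $\xi$ lie in distinct cubes.

Apply (1) with $p=q=2s$ to the functions $e(x(\xi))\psi(x)$, where $\|\psi\|_{2s}=1$ and the Fourier support of $\psi$ is sufficiently close to the origin. When the $2s$-th power is expanded, each solution contributes $1$ and every other term integrates to zero. Thus
$$J_s(N)\le D(\delta)^{2s}N^d.$$
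Since $d+2s\Gamma=E_F$, this gives the upper bound.

For the lower bound, take a rational flag and write $H=W\oplus W'$ and $\mathbb Q^d=H\oplus H'$. Consider the points
$$\xi_i=z_0+z+u_i+v_i,\qquad\xi_{s+i}=z_0+z+u_i+v_i'\qquad(1\le i\le s).$$
Here $z_0$ is a fixed integer point near the centre of the box, and $z\in H'$, $u_i\in W'$, $v_i,v_i'\in W$ are integer vectors of size at most $cN$.

By translation invariance, $z_0+z$ can be dropped from the equations. The equations with $x\in V^{W,H}$ then hold automatically. As $x$ runs over a homogeneous integral basis of a complement of $V^{W,H}$, the vector of sums $\sum_ix(u_i+v_i)$ takes $O(N^{K(W,H)})$ values.

By Cauchy–Schwarz, each choice of $z$ and $(u_i)$ gives $\gtrsim N^{2sw-K(W,H)}$ solutions. There are $\gtrsim N^{d-h+s(h-w)}$ such choices, giving $\gtrsim N^{E(W,H)}$ solutions in all. ∎

*Proof of Corollary 3.* In each case we show that $E_{\mathbb R}=E_{\mathbb Q}$. The rational flags $(0,\mathbb Q^d)$ and $(\mathbb Q^d,\mathbb Q^d)$ give the values $sd$ and $2sd-K$. Also $K(W,H)\ge w$ always.

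**(1)** The function $K(W,H)$ is a positive combination of ranks of matrices that depend continuously on bases of $W$ and $H$. So $E$ is upper semicontinuous. It is also invariant under diagonal changes of variables. Under $\operatorname{diag}(t,t^2,\dots,t^d)$ with $t\to0$, every flag converges to a coordinate flag, and the value of $E$ there is at least as large.

**(2)** Flags with $h\le1$ have $E\le2s$. For the remaining flags, work over $\mathbb C$ and write $V^W=V^{W,\mathbb C^2}$. We have
$$V^{W+W'}=V^W\cap V^{W'},\qquad V^{W\cap W'}\supset V^W+V^{W'}.$$
As in Lemma 7, it follows that $W\mapsto E(W,\mathbb C^2)$ has a unique largest maximizer. This subspace is fixed by all field automorphisms of $\mathbb C$, so it is rational.

If $W$ is the line $\{y=0\}$, then $V^W$ is spanned by $y,\dots,y^{m'}$ for some $m'$. In that case $E=3s-K+m'(m'+1)/2$, which proves the formula.

Now let $V$ be generated by one form of degree $k$ that is not a multiple of a power of a linear form. Suppose $\dim V_j=1$ for some $j<k$. A nonzero element of $V_{j+1}$ then has linearly dependent partial derivatives, so it is a multiple of some $y^{j+1}$. Thus $V_j=\langle y^j\rangle$, and all derivatives of order $k-1$ of the generator are multiples of $y$. This makes the generator a multiple of $y^k$, a contradiction.

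Hence $\dim V_j\ge2$ for $j<k$, and $K\ge k^2$. Since $m\le k-1$, we get $m(m+1)\le K$. The middle term is therefore at most the average of the other two.

**(3)** Here $K=3d+3$. Work over $\mathbb C$, and let $C$ be the symmetric trilinear form of the cubic. Put $t=h+w-d$. If $t\le0$, then $E\le d+(s-1)(h+w)\le sd$. So assume $t>0$.

If $C(u,u,H)=0$ for all $u$ in a subspace $S$, then $\dim S\le d-h$. Otherwise the remaining $d-h$ components of the gradient would have a common nontrivial zero in $S$, contradicting nonsingularity.

Let $L=\{u:C(u,W,H)=0\}$. Taking $S=W\cap L$ gives $\operatorname{codim}L\ge t$. Taking $S=W$ shows that $C(W,H,H)\ne0$. Therefore $K(W,H)\ge w+2t+3$, and
$$E(W,H)\le sd+(s-3)t-3\le\max(sd,\ 2sd-3d-3).$$

**(4)** Put $t=2d-h-w$. Then
$$2sd-K-E(W,H)=st-(d-h)-\big(K-K(W,H)\big).$$
This vanishes if $t=0$. If $t=1$, then $h=d$ and $V^{W,H}$ consists of polynomials in one linear form, so the expression is at least $s-k(k+1)/2\ge0$. If $t\ge2$, then $d-h\le t/2$, so it is at least $2s-1-K\ge0$. ∎

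## 8. Proof of Theorem 4

The first assertion is Cartan's classical prolongation property of fundamental forms. For $j\ge2$, extend a given vector to a smooth local field $z(\xi)\perp T_\xi^{j-1}$. Differentiating $z\cdot\partial^\alpha\Psi=0$ gives
$$-\partial_iz\cdot\partial^\alpha\Psi=z\cdot\partial_i\partial^\alpha\Psi\qquad(1\le|\alpha|\le j-1).$$
So $-\partial_iz\perp T_\xi^{j-2}$, and the form that it defines is the $i$-th partial derivative of the form defined by $z$. Thus $V^\xi$ is a TDI system.

Fix $\xi$. For $a$ near $\xi$, choose a smooth frame $z_1(a),\dots,z_n(a)$ with $z_\nu(a)\in T_a^{j_\nu}\cap(T_a^{j_\nu-1})^\perp$. For a cube $\tau=a+t[-1,1]^d$, use the affine frequency coordinates
$$\lambda\mapsto\big(t^{-j_\nu}z_\nu(a)\cdot(\lambda-\Psi(a))\big)_\nu .$$
In these coordinates, $u\mapsto\Psi(a+tu)$ converges in $C^1$ to the moment manifold $\Phi$ of $V^\xi$ as $(a,t)\to(\xi,0)$. For $\theta\subset\tau$ of radius $\delta$, the Fourier support of $f_\theta$ lies within $O(\delta/t)$ of the image of $\Psi(a_\theta)$.

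By Theorem 1, there is a scale $\sigma<1$ at which the decoupling constant of $V^\xi$ is at most $\sigma^{-\gamma}$. By (3), each box $\mathcal U_\alpha$ with $\alpha\in\mathcal P_\sigma$ contains a neighbourhood of $\Phi(\alpha)$. So if $|a-\xi|$, $t$ and $\delta/t$ are small enough, then $f_\tau$ decouples into its subcubes of radius $\sigma t$ with constant $\sigma^{-\gamma}$.

Finitely many such neighbourhoods of points $\xi$ cover $[-1,1]^d$. Let $D'(\rho)$ be the supremum, over all cubes of sufficiently small radius $t$, of the constant for decoupling into subcubes of radius $\rho t$. Then $D'$ satisfies (4), and the theorem follows. ∎

## References

[ABRS] M. Aka, E. Breuillard, L. Rosenzweig, N. de Saxcé, *Diophantine approximation on matrices and Lie groups*, arXiv:1603.03800.

[BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, *Finite bounds for Hölder–Brascamp–Lieb multilinear inequalities*, Math. Res. Lett. 17 (2010).

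[BD] J. Bourgain, C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).

[BDGuo] J. Bourgain, C. Demeter, S. Guo, *Sharp bounds for the cubic Parsell–Vinogradov system in two dimensions*, arXiv:1608.06346.

[BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[CC] E. Carlen, D. Cordero-Erausquin, *Subadditivity of the entropy and its relation to Brascamp–Lieb type inequalities*, Geom. Funct. Anal. 19 (2009).

[G] S. Guo, *On a binary system of Prendiville: the cubic case*, arXiv:1701.06732.

[GOZZ] S. Guo, C. Oh, R. Zhang, P. Zorin-Kranich, *Decoupling inequalities for quadratic forms*, Duke Math. J. 172 (2023).

[GZ] S. Guo, R. Zhang, *On integer solutions of Parsell–Vinogradov systems*, Invent. Math. 218 (2019).

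[GZK] S. Guo, P. Zorin-Kranich, *Decoupling for moment manifolds associated to Arkhipov–Chubarikov–Karatsuba systems*, Adv. Math. 360 (2020).

[Gu] L. Guth, *A short proof of the multilinear Kakeya inequality*, Math. Proc. Cambridge Philos. Soc. 158 (2015).

[M] D. Maldague, *Regularized Brascamp–Lieb inequalities and an application*, arXiv:1904.06450.

[O] C. Oh, *Decouplings for three-dimensional surfaces in $\mathbb R^6$*, Math. Z. 290 (2018).

[PPW] S. T. Parsell, S. M. Prendiville, T. D. Wooley, *Near-optimal mean value estimates for multidimensional Weyl sums*, Geom. Funct. Anal. 23 (2013).

[PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[W1] T. D. Wooley, *The cubic case of the main conjecture in Vinogradov's mean value theorem*, Adv. Math. 294 (2016).

[W2] T. D. Wooley, *Nested efficient congruencing and relatives of Vinogradov's mean value theorem*, Proc. Lond. Math. Soc. 118 (2019).

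[W3] T. D. Wooley, *Efficient congruencing in $\mathbb Z[t]$ modulo $t^2$*, arXiv:2611.03487.
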